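# Simulating lossy Gaussian boson sampling beyond the square root threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a classical randomized algorithm for Gaussian boson sampling with $n$ sources of fixed squeezing and an arbitrary interferometer on $m$ modes. It samples within total variation distance $\epsilon$, in time polynomial in $m$ and $1/\epsilon$, provided each photon survives with probability at most $(\ln (m/\epsilon))^{-\gamma}$, where $\gamma$ depends only on the squeezing. Thus $n/\operatorname{polylog} n$ photons may survive, where earlier algorithms allow $O(\sqrt n)$. For a random interferometer with polynomially more modes than sources, the survival probability may be a small constant. The method is Taylor interpolation in a zero-free region.

## 1. Introduction and main results

Let $V$ be an $m\times n$ complex matrix with $V^*V=I$, called the *interferometer*, and let $0<t<1$ be a number, called the *squeezing*. *Gaussian boson sampling* [H+17] produces a random vector $k=(k_1,\dots,k_m)$ of photon counts with distribution
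$$P_1(k)=\frac{(1-t^2)^{n/2}}{k_1!\cdots k_m!}\,\bigl|\operatorname{haf}\,(tVV^T)_k\bigr|^2 .$$
Here haf is the hafnian, and the subscript means that the $j$-th row and column are repeated $k_j$ times. If each photon survives independently with probability $\eta$, we denote the distribution of the surviving counts by $P_\eta$. The expected number of survivors is $\eta nt^2/(1-t^2)$.

Like its single-photon predecessor [AA13], sampling from $P_1$ is believed to be hard for classical computers, and it underlies the photonic quantum advantage experiments [Z+20], [M+22]. Photon loss is the main imperfection of these experiments, and a basic problem, raised for single photons in [AB16], is to find how much loss makes the sampling easy. Single-photon sampling is easy when $o(\sqrt n)$ photons survive [OB18], [G+19]. The same holds for $P_\eta$, since the state is then close to a classical one [Q+20]. Tensor network methods are efficient when $O(\sqrt n)$ photons survive [L+23], [O+24]. To our knowledge, no polynomial time algorithm was known for general $V$ when $n^{\alpha}$ photons survive, for any $\alpha>1/2$.

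More is known under additional assumptions. One can add enough dark counts [R+16], add a large coherent displacement [L+25], or restrict to circuits of constant depth [Oh25]. For single photons and a random interferometer with very many modes, low-order truncations approximate the probabilities at a constant noise rate, at a cost whose exponent grows with the accuracy [KK14], [R+18].

Here we show that, for every interferometer, the whole range $\alpha<1$ is classically easy. We count arithmetic operations on real numbers. We also allow spectral decompositions, evaluation of fixed analytic functions of one variable, and sampling of uniform and Gaussian variables.

**(1.1) Theorem.** *For every $0<t<1$ there are $\gamma=\gamma(t)>0$ and a randomized algorithm with the following property. Given an $m\times n$ matrix $V$ with $V^*V=I$, a number $0<\epsilon<0.1$ and*
$$0\le \eta\le \left(\ln \frac m\epsilon\right)^{-\gamma},$$
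*the algorithm samples from a distribution within total variation distance $\epsilon$ of $P_\eta$, in time polynomial in $m$ and $1/\epsilon$.*

**(1.2) Theorem.** *For every $0<t<1$ and $a\ge2$ there are $\eta_0>0$ and a randomized polynomial time algorithm with the following property. Let $n$ be large, let $n^{1+1/a}\le m\le n^a$, and let $V$ consist of $n$ columns of a Haar random $m\times m$ unitary matrix. Then, with probability $1-e^{-\Omega(n)}$ over $V$, the algorithm samples from any given $P_\eta$ with $\eta\le\eta_0$ within total variation distance $n^{-a}$.*

We prove these theorems in Sections 4 and 5.

**(1.3) The idea of the algorithm.** We generate the surviving photons one at a time. The rate at which the next photon arrives is a ratio of two hafnians, whose entries are scalar products of the rows of $V$ chosen so far. To compute it, we use the method of Barvinok [Ba16]: join the quantity to a trivial one by a complex parameter, and, in a disc free of zeros, replace its logarithm by a Taylor polynomial of logarithmic degree.

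In [Ba16] the matrix is entrywise close to the all-ones matrix. Later work treats, among other cases, random matrices with small mean [EM18], [KL26] and diffuse couplings [Yi26]. Our matrices are of a different kind. We show that the photons can be grouped into small clusters so that the interaction between the clusters is small in the *operator norm*, denoted $\|\cdot\|$. The following result then applies. We state it through Wick's formula, which writes a hafnian as a Gaussian differential operator applied to a polynomial.

**(1.4) Theorem.** *Let $\delta=10^{-6}e^{-20}$. Let the variables $\xi_1,\dots,\xi_d$ be split into blocks of size at most $D$. For each block $b$, let $p_b$ be an even polynomial in the variables of that block, with $p_b(0)=1$ and with partial derivatives of all orders at $0$ bounded by $1$ in absolute value. Let $B$ be a complex symmetric matrix with $\|B\|\le\delta D^{-3}$, and let*
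$$Z=\exp\Bigl(\frac12\sum_{i,j}B_{ij}\partial_i\partial_j\Bigr)\prod_bp_b .$$
*Then*
$$Z(0)\ne0\quad\text{and}\quad\|\nabla^2Z(0)\|\le\delta^{-1}D^3\,|Z(0)|.$$
*Given $B$, the coefficients of the $p_b$ and unit vectors $h,h'$, one can estimate $h^T\nabla^2Z(0)h'/Z(0)$ with expected absolute error at most $\epsilon$, in time polynomial in the size of the input and $1/\epsilon$.*

We prove Theorem 1.4 in Section 3. To bound the Taylor coefficients we use the forest formula [BK87], [AR95], applied to the logarithm of a determinant as in Rivasseau's loop vertex expansion [Ri07].

Our constants are far too small to bear on existing experiments. We do not treat single-photon inputs, and we leave the following case open.

**(1.5) Question.** Is there an $\eta_0=\eta_0(t)>0$ such that $P_\eta$ can be sampled in polynomial time for all $\eta\le\eta_0$ and *all* $V$?

**(1.6) Ramifications.** In Section 6 we extend Theorem 1.1 to non-uniform losses and unequal squeezing. In particular, if every layer of a circuit loses a fixed fraction of the light, then depth of order $\ln\ln m$ already makes the sampling easy.

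## 2. The algorithm

**(2.1) Notation.** For entire functions $f=\sum f_\alpha x^\alpha$ and $g=\sum g_\alpha x^\alpha$ on $\mathbb C^n$, let
$$\langle f,g\rangle=\sum_\alpha\alpha!\,f_\alpha\overline{g_\alpha}.$$
This scalar product is invariant under unitary changes of variables, and multiplication by $x_i$ is adjoint to $\partial_i$. We write $u\cdot x=\sum u_ix_i$, $\partial_h=\sum h_i\partial_i$ and $\Delta=\sum\partial_i^2$. If $g$ is a polynomial of degree at most $s$ and $|u|=1$, then
$$\|\partial_hg\|\le\sqrt s\,|h|\,\|g\|\quad\text{and}\quad\|g\|\le\|(u\cdot x)g\|\le\sqrt{s+1}\,\|g\|.\tag{2.1.1}$$

Throughout, $\kappa$ is a parameter with $1/t\le\kappa\le2/t$. For a finite multiset $S$ of unit row vectors in $\mathbb C^n$, let
$$f_S=\prod_{u\in S}(u\cdot x),\qquad g_S=e^{\kappa\Delta/2}f_S,\qquad F(S)=\|g_S\|^2.$$
The top degree part of $g_S$ is $f_S$, and $g_{S+u}=(u\cdot x+\kappa\partial_u)g_S$. Hence by (2.1.1),
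$$F(S)\ge\|f_S\|^2\ge1\quad\text{and}\quad F(S+u)\le(1+\kappa)^2(|S|+1)F(S).\tag{2.1.2}$$

Let $v_1,\dots,v_m$ be the rows of $V$. We ignore zero rows and put $u_j=v_j/|v_j|$. We identify a count vector $k$ with the multiset containing $k_j$ copies of $u_j$. We always assume that $\eta\le1/2$.

The next lemma is the standard description of photodetection as a jump process, see [SD81], with the rates written in a form that suits us.

**(2.2) Lemma.** *Consider the Markov process that starts at $k=0$ at time $0$, and at time $\tau$ jumps from $k$ to $k+e_j$ with rate*
$$\lambda_j(\tau,k)=\frac{|v_j|^2}{(1-\tau)(\kappa^2-1)}\cdot\frac{F(k+e_j)}{F(k)},\quad\text{where}\quad\kappa=\kappa(\tau)=\frac1{t(1-\tau)}.$$
*Its distribution at time $\eta$ is $P_\eta$.*

*Proof.* Let $\psi_t=(1-t^2)^{n/4}\exp(t\,x\cdot x/2)$, a function of norm $1$, and let $a^k=\prod_j\partial_{v_j}^{k_j}$. By Wick's formula, $P_1(k)=|a^k\psi_t(0)|^2/k!$. Summing over the vector $l$ of lost photons, we get $P_\tau(k)=\tau^{|k|}q_\tau(k)/k!$, where
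$$q_\tau(k)=\sum_l\frac{(1-\tau)^{|l|}}{l!}\,|a^{k+l}\psi_t(0)|^2.$$
Differentiating termwise gives $\frac{d}{d\tau}q_\tau(k)=-\sum_jq_\tau(k+e_j)$. Hence $P_\tau$ solves the forward equations of the process with rates $q_\tau(k+e_j)/q_\tau(k)$. These equations are triangular, so their solution is unique. It remains to identify the rates.

Since $V^*V=I$, the number $q_\tau(k)$ is the squared norm of $(a^k\psi_t)(\sqrt{1-\tau}\,x)$. Up to a factor independent of $k$, it therefore equals $(1-\tau)^{-|k|}\|a^k\psi_{1/\kappa}\|^2$.

The operators $b_i=(\kappa\partial_i-x_i)/\sqrt{\kappa^2-1}$ annihilate $\psi_{1/\kappa}$, and $b_i,b_i^*$ satisfy the same commutation relations as $\partial_i,x_i$. So norms do not change if we replace $b_i,b_i^*,\psi_{1/\kappa}$ by $\partial_i,x_i,1$. Since $\partial_i=(b_i^*+\kappa b_i)/\sqrt{\kappa^2-1}$, we obtain
$$\|a^k\psi_{1/\kappa}\|^2=F(k)\prod_j\left(\frac{|v_j|^2}{\kappa^2-1}\right)^{k_j},$$
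which gives the stated rates. ∎

**(2.3) Admissible partitions.** We say that a matrix $W$ with $n$ columns and linearly independent rows *controls* $S$ if
$$\|\partial_{h_1}\cdots\partial_{h_r}g_S\|\le\|g_S\|\prod_{i=1}^r|Wh_i|\quad\text{for all }r\ge1\text{ and }h_1,\dots,h_r\in\mathbb C^n.\tag{2.3.1}$$
Suppose that $S$ is partitioned into blocks $S_b$ controlled by matrices $W_b$. Let $A_b$ be the matrix consisting of the rows of $W_b$ followed by the rows of $\overline{W_b}$. Let $H$ be the block matrix with
$$H_{bb'}=A_bA_{b'}^*\quad\text{for }b\ne b',\qquad H_{bb}=0.$$
We call the partition, together with the matrices $W_b$, *$L$-admissible* if every $S_b$ has at most $L$ elements, every $W_b$ has at most $L$ rows, $\|W_b\|^2\le2L$, and
$$\|H\|\le\frac{\delta}{(1+2/t)(2L)^3}.\tag{2.3.2}$$

**(2.4) Lemma.** *There is a constant $C(t)\ge1$ such that the following holds with $\Lambda=C(t)L^4$.*

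*(a) We always have $\lambda_j(\tau,k)\le\Lambda|v_j|^2(|k|+1)$.*

*(b) Suppose we are given an $L$-admissible partition of $k$ for $\kappa=\kappa(\tau)$. Then $\lambda_j(\tau,k)\le\Lambda|v_j|^2$, and we can estimate $\lambda_j(\tau,k)/|v_j|^2$ with expected error at most $\epsilon$, in time polynomial in $2^L$, $n$, $|k|$ and $1/\epsilon$.*

*Proof.* Part (a) follows from (2.1.2). For part (b), we use variables $X=(x,y)\in\mathbb C^{2n}$ and put
$$\mathcal J=\begin{pmatrix}\kappa I&I\\I&\kappa I\end{pmatrix},\qquad\mathcal D=\tfrac12\,\partial_X^T\mathcal J\partial_X .$$
Writing $\bar f$ for the polynomial with conjugated coefficients, we define
$$\Phi_S(x,y)=e^{\mathcal D}\bigl(f_S(x)\bar f_S(y)\bigr)=\bigl\langle g_S(\,\cdot+x),\,g_S(\,\cdot+\bar y)\bigr\rangle .$$
This is an even polynomial with $\Phi_S(0)=F(S)$. Commuting $e^{\mathcal D}$ with the factors $u\cdot x$ and $\bar u\cdot y$, we get
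$$F(S+u)=\Bigl[\bigl(1+(\kappa u\cdot\partial_x+u\cdot\partial_y)(\bar u\cdot\partial_x+\kappa\bar u\cdot\partial_y)\bigr)\Phi_S\Bigr](0).\tag{2.4.1}$$

Let $\widehat W_b$ be the block diagonal matrix with blocks $W_b$ and $\overline{W_b}$. By (2.3.1), the polynomial $g_{S_b}$ depends only on $W_bx$. Hence
$$\Phi_{S_b}(X)=F(S_b)\,p_b(\widehat W_bX)$$
for an even polynomial $p_b$ in at most $2L$ variables with $p_b(0)=1$. Apply (2.3.1) to vectors $h_i$ for which the $W_bh_i$ are coordinate vectors. By the Cauchy–Schwarz inequality, all partial derivatives of $p_b$ at $0$ are bounded by $1$. After a unitary change of variables, $g_{S_b}$ has at most $L$ variables and degree at most $L$, so $p_b$ can be computed in time polynomial in $2^L$ and $n$.

Let $B_{bb'}=\widehat W_b\mathcal J\widehat W_{b'}^T$ for $b\ne b'$ and $B_{bb}=0$, and let $Z$ be as in Theorem 1.4. Since $f_S=\prod_bf_{S_b}$, the Leibniz rule gives
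$$\Phi_S(X)=Z\bigl(\widehat W_1X,\widehat W_2X,\dots\bigr)\prod_bF(S_b).\tag{2.4.2}$$
Let $W$ be the matrix consisting of the rows of all the $W_b$, and let the subscript $0$ denote erasing the diagonal blocks. After reordering the variables,
$$B=\begin{pmatrix}\kappa(WW^T)_0&(WW^*)_0\\(\overline WW^T)_0&\kappa(\overline WW^*)_0\end{pmatrix}.$$
The four matrices with subscript $0$ are submatrices of $H$. Therefore
$$\|B\|\le(1+\kappa)\|H\|\le\delta(2L)^{-3}\quad\text{and}\quad\|W\|^2\le2L+\|H\|\le3L .$$
By (2.4.1) and (2.4.2),
$$\frac{F(S+u)}{F(S)}=1+\frac{h^T\nabla^2Z(0)h'}{Z(0)},$$
where the $b$-th blocks of $h$ and $h'$ are the images of $(\kappa u,u)$ and $(\bar u,\kappa\bar u)$ under $\widehat W_b$. Thus $|h|^2,|h'|^2\le3L(1+\kappa^2)$. Part (b) now follows from Theorem 1.4 with $D=2L$. ∎

**(2.5) The sampler.** We need three ingredients:

- an integer $L$ with $\Lambda\eta\le1$;
- numbers $w_j\ge|v_j|^2$ with $\sum_jw_j\le2n$;
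- a *partition rule* which, given $\kappa$ and $k$, either returns an $L$-admissible partition of $k$ or fails.

Independently for each $j$, we generate *proposals* of type $j$ by a Poisson process of rate $\Lambda w_j$ on $[0,\eta]$. If there are more than $8n/\epsilon$ proposals in total, we output $0$. Otherwise we start with $k=0$ and process the proposals in order of time.

At a proposal of type $j$ at time $\tau$, we apply the rule to $\kappa(\tau)$ and the current $k$. If the rule fails, we reject the proposal. If it succeeds, we estimate $\lambda_j(\tau,k)/(\Lambda w_j)$ with expected error at most $\epsilon/(8n)$, and move the estimate to the nearest point of $[0,1]$. With that probability we replace $k$ by $k+e_j$. At the end we output $k$.

**(2.6) Lemma.** *Suppose that for every fixed $\kappa$, the probability that the rule fails on some sub-multiset of the proposals is at most $\pi$. Then the output is within total variation distance $\epsilon/2+8n^2\sqrt\pi$ of $P_\eta$.*

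*Proof.* The number $K$ of proposals is Poisson with mean at most $2n$. Hence $K>8n/\epsilon$ with probability at most $\epsilon/4$, and $\mathbb E(K+1)^2\le16n^2$.

Without the cutoff on $K$, the algorithm runs a Markov process $k_\tau$ with some rates $\tilde\lambda_j$. Couple it with the process of Lemma 2.2 so that the two jump together as often as possible. They separate with probability at most
$$\int_0^\eta\mathbb E\sum_j\bigl|\lambda_j(\tau,k_\tau)-\tilde\lambda_j(\tau,k_\tau)\bigr|\,d\tau .$$
By Lemma 2.4, the sum is at most $\Lambda\epsilon/4$ if the rule succeeds on $k_\tau$, and at most $2n\Lambda(K+1)$ if it fails. By the Cauchy–Schwarz inequality and $\Lambda\eta\le1$, the integral is at most $\epsilon/4+8n^2\sqrt\pi$. ∎

## 3. Proof of Theorem 1.4

Let $\mathcal U=\{\zeta\in\mathbb C^d:|\operatorname{Im}\zeta_i|\le1\text{ for all }i\}$. In this section, expectations of functions on $\mathcal U$ are taken with respect to the standard Gaussian measure on $\mathbb R^d$.

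**(3.1) Lemma.** *Let $U$ and $\phi$ be holomorphic near $\mathcal U$. Suppose that on $\mathcal U$ the function $U$ is bounded, $|\phi|\le1$, and $|\partial_iU|\le1/22$ for all $i$. Then for $|z|<2$ we have $\mathbb Ee^{zU}\ne0$ and*
$$\frac{\mathbb E\,\phi e^{zU}}{\mathbb E\,e^{zU}}=\sum_{r\ge0}c_rz^r .$$
*Here $c_r$ is the mean of a random variable bounded by $2^{-r}$ in absolute value. This variable can be sampled in time polynomial in $r$ and $d$, using $r$ values of $\nabla U$ and one value of $\phi$.*

*Proof.* The expansion holds near $z=0$, and $r!\,c_r$ is the joint cumulant of $\phi$ and $r$ copies of $U$. The forest formula [BK87], [AR95] states that, for smooth functions with bounded derivatives, this cumulant equals
$$\sum_{\mathcal T}\mathbb E\prod_{\{a,b\}\in\mathcal T}\bigl(\nabla_{\zeta^a}\cdot\nabla_{\zeta^b}\bigr)\ \phi(\zeta^0)\prod_{a=1}^rU(\zeta^a).\tag{3.1.1}$$
The sum is over trees $\mathcal T$ on $\{0,\dots,r\}$. The edges of $\mathcal T$ carry independent uniform labels from $[0,1]$. Given the labels, $\zeta^0,\dots,\zeta^r$ are jointly Gaussian standard vectors in $\mathbb R^d$, and the cross-covariance of $\zeta^a$ and $\zeta^b$ is $I$ times the smallest label on the path from $a$ to $b$.

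Root $\mathcal T$ at $0$ and let $n_a$ be the number of children of $a$. Let $z_1,\dots,z_r$ be independent uniform points of the unit circle. Working from the leaves, define for $a\ne0$ the vectors
$$y_a=22\Bigl(\prod_b\bar z_b\Bigr)\nabla U\Bigl(\zeta^a+\frac1{n_a}\sum_bz_by_b\Bigr),$$
where $b$ runs over the children of $a$. For a leaf this means $y_a=22\nabla U(\zeta^a)$. Define the number $y_0$ by the same formula with $\phi$ in place of $22\nabla U$. By induction, all coordinates of all $y_a$ are bounded by $1$, and all arguments lie in $\mathcal U$.

Averaging $y_a$ over the $z_b$ of its children extracts $n_a^{-n_a}$ times the mixed derivative in the directions $y_b$. Hence the term of $\mathcal T$ in (3.1.1) equals $22^{-r}\prod_an_a^{n_a}\,\mathbb Ey_0$.

There are $\prod_an_a!$ ways to order the children at all vertices of $\mathcal T$, and each rooted plane tree with $r$ edges has $r!$ labelings. Therefore
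$$c_r=\mathbb E\left[\operatorname{Cat}(r)\,22^{-r}\,y_0\prod_a\frac{n_a^{n_a}}{n_a!}\right],$$
where the tree is now uniform among the $\operatorname{Cat}(r)\le4^r$ rooted plane trees with $r$ edges. Such a tree is easily sampled from the Catalan recurrence. Since $\sum_an_a=r$, the variable in brackets is bounded by $(4e/22)^r\le2^{-r}$.

Finally, take $\phi$ proportional to $U$. The Taylor series of the logarithmic derivative of the entire function $\mathbb Ee^{zU}$ then converges for $|z|<2$. So this function has no zeros there, and the expansion holds in the whole disc for every $\phi$. ∎

**(3.2) Proof of Theorem 1.4.** We first write each $p_b$ as an average of Gaussians. Let $R=10^3e^{10}D^2$. Let $\omega$ range over the torus $|\omega_1|=\dots=|\omega_d|=1$ with its Haar probability measure, and let $\omega_b$ and $\xi_b$ denote the $b$-th blocks of $\omega$ and $\xi$. Put
$$q_b(\omega_b)=1+\sum_{r\ge1}\ \sum_{|\alpha|=2r}\frac{\partial^\alpha p_b(0)}{R^r(2r-1)!!}\,\omega_b^{-\alpha}.$$
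Comparing coefficients, we see that
$$p_b(\xi_b)=\int q_b(\omega_b)\exp\bigl(R(\omega_b\cdot\xi_b)^2/2\bigr)\,d\omega_b .$$

Let $Y$ be the block diagonal matrix with blocks $R\,\omega_b\omega_b^T$. If all $|\omega_i|\le e^5$, then
$$\|Y\|\le Re^{10}D=10^{-3}\delta^{-1}D^3,\quad\text{and so}\quad\|Y\|\,\|B\|\le10^{-3}.$$
We use the standard identity of power series in $z$,
$$e^{z\,\partial^TB\partial/2}\,e^{\xi^TY\xi/2}=\det(I-zYB)^{-1/2}\exp\bigl(\xi^T(I-zYB)^{-1}Y\xi/2\bigr).$$
The right side is holomorphic for $|z|\le2$, uniformly in $\omega$. We may therefore set $z=1$ and integrate termwise:
$$Z(\xi)=\int\prod_bq_b\cdot\det(I-YB)^{-1/2}\exp\bigl(\xi^T(I-YB)^{-1}Y\xi/2\bigr)\,d\omega .$$

Now substitute $\omega_j=e^{5i\zeta_j}$ with $\zeta$ standard Gaussian. Each $\omega_j$ has density $\vartheta(\omega_j)=\sum_{l\in\mathbb Z}e^{-25l^2/2}\omega_j^l$ on the circle. Hence
$$Z(0)=\mathbb Ee^U\quad\text{and}\quad h^T\nabla^2Z(0)h'=\mathbb E\,\phi e^U,$$
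where
$$U=\sum_b\ln q_b-\sum_j\ln\vartheta(\omega_j)-\frac12\operatorname{tr}\ln(I-YB),\qquad\phi=h^T(I-YB)^{-1}Yh'.$$

On $\mathcal U$ we have $e^{-5}\le|\omega_j|\le e^5$. We bound the derivatives $\partial_j=\partial/\partial\zeta_j$ of the three parts of $U$.

- The terms of $q_b$ with $|\alpha|=2r$ contribute at most $(De^5)^{2r}R^{-r}=10^{-3r}$ to its absolute value, and at most $10r\cdot10^{-3r}$ to that of its derivative. So $|q_b-1|<0.002$ and $|\partial_j\ln q_b|<0.011$. Only one $q_b$ depends on $\zeta_j$.
- We have $|\vartheta-1|\le2\sum_{l\ge1}e^{5l-25l^2/2}<0.002$, and similarly $|\partial_j\ln\vartheta(\omega_j)|<0.006$.
- The trace norm of $\partial_jY$ is at most $10Re^{10}D$. So the derivative of the last part is at most $5\cdot10^{-3}/(1-10^{-3})<0.006$.

Thus $U$ is bounded and $|\partial_jU|<1/22$ on $\mathcal U$. Moreover, $|\phi|\le\delta^{-1}D^3/2$ there. Lemma 3.1 with $z=1$ gives $Z(0)\ne0$ and the bound on $\nabla^2Z(0)$.

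For the algorithm, we keep the first $O(\ln(2D/\epsilon))$ terms of the Taylor series. We estimate each coefficient by the average of $O(D^6/\epsilon^2)$ independent samples. The errors of the successive terms decrease geometrically, so the total expected error is at most $\epsilon$. ∎

## 4. Proof of Theorem 1.1

We fix $\kappa$ and put $c=6+\log_2(1/t)$. We build the blocks of a partition by merging, and first determine what a merge does to the controlling matrices.

**(4.1) Lemma.** *Let $W_1$ and $W_2$ control non-empty multisets $S_1$ and $S_2$ of sizes $s_1$ and $s_2$. Let $S=S_1+S_2$ and $s=s_1+s_2$. Put*
$$M=2\ell^2\,(W_1^*W_1+W_2^*W_2),\quad\text{where}\quad\ell^2=\binom s{s_1}^{2c}\frac{F(S_1)F(S_2)}{F(S)}.$$
*Let $W$ be a matrix with independent rows such that $W^*W=2\min(M,s)$, the minimum being applied to the eigenvalues. Then $W$ controls $S$.*

*Proof.* By the Leibniz rule, $g_S=g_{S_1}*g_{S_2}$, where
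$$f*g=\sum_\alpha\frac{\kappa^{|\alpha|}}{\alpha!}\,\partial^\alpha f\,\partial^\alpha g .$$
Assume that $s_1\le s_2$ and let $\beta=\binom s{s_1}$, so that $\beta\ge\max(s,2^{s_1})$. We claim that
$$\|f*g\|\le\beta^c\|f\|\,\|g\|\quad\text{whenever}\quad\deg f\le s_1,\ \deg g\le s_2.\tag{4.1.1}$$
The norm of a homogeneous polynomial of degree $p$ is $\sqrt{p!}$ times the Euclidean norm of its symmetric tensor. Also, the norm of a contraction of two tensors is at most the product of their norms. So for homogeneous $f$ and $g$ of degrees $p$ and $q$, the part of $f*g$ with $|\alpha|=r$ has norm at most
$$\kappa^r\left[\binom pr\binom qr\binom{p+q-2r}{p-r}\right]^{1/2}\|f\|\,\|g\|.$$
Each binomial coefficient is at most $\beta$, and $\kappa^r\le\beta^{\log_2(2/t)}$. There are at most $s^3\le\beta^3$ triples $(p,q,r)$. This proves (4.1.1), and also shows that $\ell\ge1$.

Each $\partial_h$ is a derivation of the product $*$. Hence, for $r\ge1$,
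$$\|\partial_{h_1}\cdots\partial_{h_r}g_S\|\le\ell\,\|g_S\|\prod_i\bigl(|W_1h_i|+|W_2h_i|\bigr)\le\|g_S\|\prod_i|M^{1/2}h_i|.\tag{4.1.2}$$
Write $h_i=h_i'+h_i''$, where $h_i'$ is the component in the eigenspaces of $M$ with eigenvalues at most $s$. Expand by multilinearity. In each term, bound the derivatives along the $h_i'$ by (4.1.2), and then those along the $h_i''$ by (2.1.1). This gives
$$\|\partial_{h_1}\cdots\partial_{h_r}g_S\|\le\|g_S\|\prod_i\bigl(|M^{1/2}h_i'|+\sqrt s\,|h_i''|\bigr)\le\|g_S\|\prod_i|Wh_i|.\qquad∎$$

**(4.2) Clusters.** Let $L$ be an integer, sufficiently large in terms of $t$, and let $\theta=L^{-10}$. Let $\mathcal X$ be a finite set whose elements $a$ carry unit row vectors $u_a$.

We define *clusters* $C$ and their controlling matrices $W_C$ recursively. We form $A_C$ from $W_C$ as in (2.3), and put
$$Q_C=A_C^*A_C=W_C^*W_C+\overline{W_C^*W_C}.$$
Two clusters are *linked* if $\operatorname{tr}Q_CQ_{C'}>\theta^2$. This trace is the squared Frobenius norm of $A_CA_{C'}^*$.

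Every element $a$ is a cluster, with $W_a=u_a$. Every unordered pair of disjoint linked clusters is a cluster. Its underlying set is the union, and its matrix is given by Lemma 4.1. Thus a cluster is a subset of $\mathcal X$ together with a binary tree of merges.

If $C$ has $s$ elements, then $W_C$ has at most $s$ rows and $\|W_C\|^2\le2s$, so $\operatorname{tr}Q_C\le4s^2$. If $C$ is merged from $C_1$ and $C_2$, then
$$F(C)\,Q_C\preceq4\binom s{s_1}^{2c}F(C_1)F(C_2)\,(Q_{C_1}+Q_{C_2}).\tag{4.2.1}$$
Moreover, by (2.3.1) and (2.1.2),
$$F(C)\operatorname{tr}Q_C\ge\sum_i\|\partial_ig_C\|^2\ge\|f_C\|^2\ge1.\tag{4.2.2}$$

Let $\Pi\subset\mathcal X$ contain each element $a$ independently with probability $\nu_a$, and put $\nu(C)=\prod_{a\in C}\nu_a$. In Lemmas 4.3–4.5 we assume that
$$|\mathcal X|\le e^{3L}\quad\text{and}\quad\sum_a\nu_a\,u_a^*u_a\preceq\sigma I,\quad\text{where}\quad\sigma=L^{-2c-24}.\tag{4.2.3}$$
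Let $\mathcal C$ be the set of clusters with at most $L$ elements.

**(4.3) Lemma.** *We have $\sum_{C\in\mathcal C}\nu(C)Q_C\preceq4\sigma I$. The probability that $\Pi$ contains a cluster with more than $L$ elements is at most $ne^{-L}$.*

*Proof.* Let
$$\mu_s=\Bigl\|\sum_{|C|=s}\nu(C)F(C)Q_C\Bigr\|.$$
Then $\mu_1\le2\sigma$. Fix a cluster $C_1$ with at most $s$ elements. The sum of $\nu(C_2)F(C_2)$ over the clusters of size $s_2$ linked to $C_1$ is at most
$$\theta^{-2}\sum_{|C_2|=s_2}\nu(C_2)F(C_2)\operatorname{tr}Q_{C_1}Q_{C_2}\le4s^2\theta^{-2}\mu_{s_2}.$$
Summing $Q_{C_1}+Q_{C_2}$ over unordered pairs is the same as summing $Q_{C_1}$ over ordered pairs. Hence (4.2.1) gives
$$\mu_s\le16s^2\theta^{-2}\sum_{s_1+s_2=s}\binom s{s_1}^{2c}\mu_{s_1}\mu_{s_2}.$$
By induction, for $s\le2L$,
$$\mu_s\le2\sigma\,(s!)^{2c}\bigl(32(2L)^3\sigma\theta^{-2}\bigr)^{s-1}\le2\sigma\bigl(32(2L)^{2c+3}\sigma\theta^{-2}\bigr)^{s-1}\le2\sigma e^{1-s}.$$
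Since $F\ge1$, the first claim follows.

A cluster with more than $L$ elements contains one whose size lies in $(L,2L]$. By (4.2.2), the expected number of the latter in $\Pi$ is at most $n\sum_{L<s\le2L}\mu_s\le ne^{-L}$. ∎

Let $\Pi'\subset\mathcal C$ contain each cluster $C$ *independently* with probability $\nu(C)$. The splitting argument of van den Berg and Kesten [BK85] allows us to replace $\Pi$ by $\Pi'$.

**(4.4) Lemma.** *Let $\mathcal F$ be a collection of families of pairwise disjoint clusters from $\mathcal C$. The probability that $\Pi$ contains all clusters of some family in $\mathcal F$ is at most the probability that $\Pi'$ does.*

*Proof.* To every pair $(a,C)$ with $a\in C$, assign a Bernoulli variable with mean $\nu_a$. Call $C$ present if all of its variables equal $1$. If for each $a$ the variables $(a,C)$ coincide, we get the first model. If they are independent, we get the second.

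We pass from the first model to the second one element $a$ at a time. Condition on the variables of all other elements. Each family uses at most one variable of $a$. So the event is certain, or impossible, or says that at least one of a specified non-empty set of variables of $a$ equals $1$. In the last case its probability is $\nu_a$ before the change and at least $\nu_a$ after it. ∎

For $C,C'\in\mathcal C$, let $K_{CC'}=A_CA_{C'}^*$ if $C$ and $C'$ are not linked, and let $K_{CC'}=0$ otherwise. For a family of clusters, consider the corresponding principal submatrix of $K$ with its diagonal blocks erased. If the clusters are pairwise disjoint and unlinked, this is the matrix $H$ of (2.3). We bound it by sampling columns first and rows afterwards, as in [RV07], [Tr08].

**(4.5) Lemma.** *With probability at least $1-e^{-L}$, this matrix for the family $\Pi'$ has norm at most $4L^6\theta$.*

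*Proof.* By Lemma 4.3, for every $C\in\mathcal C$,
$$\sum_{C'\in\mathcal C}\nu(C')\operatorname{tr}Q_CQ_{C'}\le16L^2\sigma\le\theta^2.\tag{4.5.1}$$
Let $\nu$ also denote the diagonal matrix with blocks $\nu(C)I$. We claim that
$$\|\nu^{1/2}K\nu^{1/2}\|\le2\theta.\tag{4.5.2}$$
If the linked pairs were retained, the norm would be $\|\sum_C\nu(C)Q_C\|\le4\sigma\le\theta$. By Schur's test, the linked pairs contribute at most
$$\max_C\sum_{C'\text{ linked to }C}\nu(C')\,\|A_CA_{C'}^*\|,$$
which is at most $\theta$ by (4.5.1). This proves (4.5.2).

We have $|\mathcal C|\le(8|\mathcal X|)^L$, so the size $N$ of $K$ is at most $e^{4L^2}$. Put $\Gamma=L^3$. We use the matrix Chernoff bound [Tr12, Theorem 1.1] in the following form. Consider a sum of independent positive semidefinite matrices of size at most $N$, each of norm at most $\rho$, whose total mean has norm at most $\mu$. Then the sum has norm at most $8\mu+\Gamma\rho$, except with probability $Ne^{-\Gamma}$.

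Let $\chi$ and $\chi'$ be independent copies of the coordinate projection onto the blocks of $\Pi'$. We apply the bound three times.

1. By (4.5.1) and the scalar case, for all $C$ simultaneously, the $C$-th block row of $K\chi'$ has squared Frobenius norm at most $(8+\Gamma)\theta^2\le2\Gamma\theta^2$.
2. The matrix $\nu^{1/2}K\chi'K\nu^{1/2}$ is a sum over the selected block columns. Here $\rho=\theta^2$ by (4.5.1) and $\mu=4\theta^2$ by (4.5.2). Hence $\|\nu^{1/2}K\chi'\|^2\le2\Gamma\theta^2$.
3. Given such a $\chi'$, the matrix $\chi'K\chi K\chi'$ is a sum over the selected block rows, with $\rho=\mu=2\Gamma\theta^2$. Hence $\|\chi K\chi'\|^2\le4\Gamma^2\theta^2$.

Thus $\|\chi K\chi'\|\le2\Gamma\theta$, except with probability $3Ne^{-\Gamma}$.

Now label the clusters by distinct binary strings of length $\Gamma$. Let $K_l$ be the submatrix of $K$ whose rows are the clusters of $\Pi'$ with $l$-th digit $0$, and whose columns are those with $l$-th digit $1$. It is distributed as a submatrix of $\chi K\chi'$.

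The pairs in $K_l$ whose labels agree before position $l$ form a direct sum of submatrices of $K_l$, which has norm at most $\|K_l\|$. These direct sums and their adjoints add up to the matrix in the lemma. Its norm is therefore at most $2\Gamma\cdot2\Gamma\theta=4L^6\theta$, except with probability $3\Gamma Ne^{-\Gamma}\le e^{-L}$. ∎

**(4.6) Proof of Theorem 1.1.** We run the sampler (2.5) with $w_j=|v_j|^2$ and $L=\lceil6\ln(m/\epsilon)\rceil+L_0$, where $L_0=L_0(t)$ is a large integer. Since $\ln(m/\epsilon)>2$, we can choose $\gamma(t)$ so that the hypothesis on $\eta$ implies $\Lambda\eta\le\sigma$.

The partition rule starts from singletons and merges linked clusters, in some fixed order, until no two are linked. It fails if a cluster with more than $L$ elements appears, or if (2.3.2) is violated at the end. It takes time polynomial in $2^L$, $n$ and $|k|$. So the whole algorithm is polynomial in $m$ and $1/\epsilon$.

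It remains to bound the probability of failure. Give each proposal an independent uniform label from $\{1,\dots,\lceil e^L\rceil\}$. Let $\mathcal X$ be the set of all pairs (type, label), where an element of type $j$ carries the vector $u_j$. Let $\Pi$ be the set of pairs that occur. The elements of $\mathcal X$ occur independently, and (4.2.3) holds because $\sum_jv_j^*v_j=I$. Two proposals receive the same pair with probability at most $me^{-L}$.

Apply Lemma 4.4 to the families of pairwise disjoint unlinked clusters with $\|H\|>4L^6\theta$, and use Lemmas 4.3 and 4.5. Except with probability $3me^{-L}$, the proposals contain no cluster with more than $L$ elements and no such family. For large $L_0$, the number $4L^6\theta=4L^{-4}$ is below the bound in (2.3.2). In that event the rule succeeds on every sub-multiset of the proposals.

By Lemma 2.6, the total variation distance is at most
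$$\epsilon/2+8m^2\sqrt{3me^{-L}}\le\epsilon.\qquad∎$$

## 5. Proof of Theorem 1.2

Now $L=\lceil a(3a+6)\rceil$ is a constant, and so is $\Lambda$. We run the sampler with $\epsilon=n^{-a}$ and $w_j=2n/m$.

The blocks of the partition consist of the copies of a single $u_j$. If there are $s$ copies, the polynomial $g$ of the block has degree $s$ and depends only on $u_j\cdot x$. By (2.1.1), the block is controlled by $W_j=\sqrt s\,u_j$. The rule fails if this partition is not $L$-admissible.

Fix $0<\rho\le1/4$ such that $16L\rho$ is at most the right side of (2.3.2). For a fixed unit row vector $y\in\mathbb C^m$, the vector $yV$ is distributed as the first $n$ coordinates of a normalized complex Gaussian vector in $\mathbb C^m$. By Bernstein's inequality, there is an absolute constant $c_1>0$ such that
$$\left|\frac mn|yV|^2-1\right|\le\rho\quad\text{and}\quad\frac mn\,\bigl|(yV)\cdot(yV)\bigr|\le\rho,\tag{5.1}$$
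except with probability $O(e^{-c_1\rho^2n})$. In particular, $|v_j|^2\le w_j$ for all $j$ with probability $1-e^{-\Omega(n)}$.

The proposals are independent of $V$. Take $\eta_0\le1/(2\Lambda)$. The number of proposals of each type is Poisson with mean at most $n/m\le n^{-1/a}$. So some type occurs more than $L$ times with probability at most $mn^{-L/a}\le n^{-2a-6}$. The set $J$ of types that occur has at most $4\Lambda\eta_0n$ elements, except with probability $e^{-\Omega(n)}$.

Given $J$, let $V_J$ be the corresponding submatrix of rows. Apply (5.1) to a $1/4$-net of the unit sphere of $\mathbb C^J$ with at most $9^{2|J|}$ points. The norm of a Hermitian or a complex symmetric matrix is at most twice the largest absolute value of its form on such a net. So if $\eta_0$ is small enough, then with probability $1-e^{-\Omega(n)}$,
$$\left\|\frac mnV_JV_J^*-I\right\|\le2\rho\quad\text{and}\quad\left\|\frac mnV_JV_J^T\right\|\le2\rho .$$

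Suppose that all these events hold, and consider any sub-multiset of the proposals. Erasing the diagonal at most doubles a norm. Passing from the rows $\sqrt{m/n}\,v_j$ to the rows $W_j$ multiplies it by at most $L/(1-2\rho)\le2L$. Hence $(WW^*)_0$ and $(WW^T)_0$ have norms at most $8L\rho$. Therefore $\|H\|\le16L\rho$, and the rule succeeds for every $\kappa$.

By Markov's inequality, for all $V$ outside a set of measure $e^{-\Omega(n)}$, Lemma 2.6 applies with $\pi=2n^{-2a-6}$. The total variation distance is then at most $n^{-a}/2+12n^{-a-1}\le n^{-a}$ for large $n$. ∎

## 6. Ramifications

A general lossy linear network is described by an $m\times n$ transmission matrix $T$ with $\|T\|\le1$. If the sources have squeezings $t_1,\dots,t_n$, the output is the centered Gaussian state determined by its second moments
$$T\operatorname{diag}\Bigl(\frac{t_i^2}{1-t_i^2}\Bigr)T^*\quad\text{and}\quad T\operatorname{diag}\Bigl(\frac{t_i}{1-t_i^2}\Bigr)T^T .$$
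The distribution $P_\eta$ corresponds to $T=\sqrt\eta\,V$ and $t_i=t$.

**(6.1) Non-uniform losses.** Suppose that all $t_i=t$ and $\|T\|^2\le\eta$. Append the $n$ rows of $(I-T^*T/\eta)^{1/2}$ to $T/\sqrt\eta$. The resulting matrix $V$ satisfies $V^*V=I$, and the first $m$ coordinates of a sample from $P_\eta$ have the required distribution. So Theorem 1.1 holds for every network with $\|T\|^2\le\eta$, with $m+n$ in place of $m$.

In particular, suppose that each layer of a circuit transmits at most a fixed fraction $\lambda<1$ of the light. Then $\|T\|^2$ decreases exponentially with the depth. The output can be sampled in polynomial time as soon as the depth exceeds $C(t,\lambda)\ln\ln((m+n)/\epsilon)$, whatever the geometry of the circuit. The square root threshold gives this conclusion only at depth of order $\ln n$. Threshold detectors and dark counts are covered too, by post-processing the counts.

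**(6.2) Unequal squeezing.** Suppose that $t\le t_i\le t'$ for fixed $0<t\le t'<1$. Choose real $\alpha_i$ and $\beta_i$ with
$$\alpha_i^2+\beta_i^2=\frac{t_i^2(1-t^2)}{t^2(1-t_i^2)}\quad\text{and}\quad\alpha_i^2-\beta_i^2=\frac t{t_i}\,(\alpha_i^2+\beta_i^2).$$
Replace the $i$-th column $T_i$ of $T$ by the two columns $\alpha_iT_i$ and $\sqrt{-1}\,\beta_iT_i$, each fed by a source of squeezing $t$. The second moments do not change, and $\|T\|$ grows by at most a factor depending on $t$ and $t'$. Hence (6.1) applies, with the bound on $\eta$ divided by a constant.
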